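\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\tab}{\hspace{.15in}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{Exact Sampling from Perfect Matchings of Arbitrary\\
Bipartite Graphs in Almost Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We draw a perfect matching exactly uniformly from any bipartite graph on
$2n$ nodes in expected time $n^{2+o(1)}$. Huber's acceptance/rejection
algorithm takes time $O(n^{1.5+.5/\gamma})$ when all degrees are close to
$\gamma n$. For general graphs the fastest previous method, due to Chen, Guo,
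Vigoda and Yang, is approximate and takes time $\tO(n^3)$. We also estimate
the permanent of any 0-1 matrix to within a factor $1+\sigma$, with
probability at least $1-\delta$, in expected time
$(n^{2+o(1)}+\tO(n^2/\sigma^2))\log(2/\delta)$. When the input is a matrix,
the exponent 2 is optimal for both problems. The proof combines a mixing
bound for a chain on matchings, valid from every starting state, with a
stochastic Newton method that scales the matrix until most of the weight lies
on perfect matchings.
\end{abstract}

\section{The Problem.}

Let $A$ be an $n\times n$ 0-1 matrix. Its rows and columns are the nodes of a
bipartite graph $G=(V,E)$, with an edge wherever $A$ has a 1. The set
$\Omega$ of perfect matchings of $G$ has size $\per(A)$. We want to draw
uniformly from $\Omega$, and to estimate $\per(A)$, whose exact computation
is $\sharp P$ complete~\cite{valiant}. One maximum flow computation detects
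whether $\Omega$ is empty, so we assume that it is not.

Jerrum and Sinclair~\cite{js} solved both problems approximately for graphs
of minimum degree at least $n/2$, and Jerrum, Sinclair and Vigoda~\cite{jsv}
did so for all bipartite graphs. The time was reduced to $\tO(n^7)$
in~\cite{bsvv}, to $\tO(n^6)$ in~\cite{cvy}, and to $\tO(n^3)$ by Chen, Guo,
Vigoda and Yang~\cite{cgvy}. That is the best general bound we know of.

Huber~\cite{huber} gave an exact sampler. For nearly regular graphs of degree
$\gamma n$ its expected time is $O(n^{1.5+.5/\gamma})$. Huber and
Law~\cite{huberlaw} treated irregular graphs of minimum degree $\gamma n$
with $\gamma>1/2$, again with an exponent depending on $\gamma$. G\"obel,
Liu, Manurangsi and Pappik~\cite{glmp} obtained a polynomial time exact
sampler for all bipartite graphs by correcting the output of a Markov chain.

This leaves two questions. Can Huber's exponent be replaced by 2 for every
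$\gamma$? If so, are density and regularity needed at all? We show that
\emph{every} bipartite graph can be sampled exactly in expected time
$n^{2+o(1)}$ (Theorem~\ref{THM:sample}), and that its permanent can be
approximated within the same time (Theorem~\ref{THM:count}).

No smaller exponent is possible for matrix input. The upper triangular matrix
of ones has one perfect matching, and changing any zero to a one creates
another. On this input a sampler, or an estimator of small relative error,
must therefore read each zero with probability bounded below.

We use unit cost real arithmetic, including exponentials, logarithms and
uniform random numbers. Put $\ell=\ln n$. We assume $n$ is large, since
bounded $n$ can be handled by enumeration. The notation $\tO$ hides powers of
$\ell$, or of $\ln(n/\sigma)$ when an accuracy $\sigma$ is involved. ``With
high probability'' means with probability $1-O(n^{-C})$, where the constant
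$C$ can be chosen as large as we like.

\subsection{The Hole Chain.}

Give the edges activities $\lambda_e>0$. For a matching $M$, perfect or not,
let
$$\lambda(M)=\prod_{e\in M}\lambda_e,\qquad Z=\sum_M\lambda(M),\qquad
\mu(M)=\lambda(M)/Z.$$
An unmatched node is a \emph{hole}, and $h_v(M)$ is the indicator that $v$ is
a hole. Write
$$p_v=\E_\mu h_v,\qquad N=\sum_v p_v,\qquad
\Lambda=\max_v\sum_{e\ni v}\lambda_e,\qquad \Phi=-\ln\mu(\Omega).$$
Note that $p_v\ge1/(1+\Lambda)$.

The \emph{hole chain} runs in continuous time. Each edge of the matching is
deleted at rate 2. Each hole $u$ fires along each edge $uv$ at rate
$\lambda_{uv}$; this inserts $uv$ and removes the edge that covered $v$, if
there was one. These are the moves of~\cite{js} with different rates, and the
chain is reversible for $\mu$. The next two lemmas are proved in
Section~\ref{SEC:analysis}.

\begin{lem}\label{LEM:mix}
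For each constant $C\ge5$ there is $t_0=O(\ell^2)$ such that the following
hold whenever $\Lambda\le n^3$.
\begin{enumerate}
\item[(a)] From every start, the law at time $t_0$ is within total variation
distance $n^{-C}$ of $\mu$.
\item[(b)] If all activities are at least $n^{-C}$, then
$|P_{t_0}(M,M')/\mu(M')-1|\le n^{-C}$ for all $M,M'$.
\end{enumerate}
\end{lem}

\begin{lem}\label{LEM:tail}
If $(X_t)$ is the stationary hole chain, $o$ is a node and $s\ge1$, then
$$\Pr\Big(\int_0^1h_o(X_t)\,dt>5s^2p_o\Big)\le2e^{1-s}.$$
\end{lem}

The closest earlier work is~\cite{cgvy}. Given suitable hole weights, it
already draws an approximate sample in time $\tO(n^2)$, using a spectral gap
from a Bochner identity and the Heilmann--Lieb theorem. Its cubic cost comes
from learning the weights. Our proof of Lemma~\ref{LEM:mix} also begins with
a Bochner identity, in the manner of~\cite{bcdp}. It continues through a
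super-Poincar\'e inequality, the route that Miao and Yin~\cite{miaoyin} take
for Glauber dynamics on matchings at fixed activity. Lemma~\ref{LEM:tail}
uses the path switching coupling of~\cite{cvy}, and related variance bounds
appear in~\cite{cgvy,miaoyin}. Our additions are mixing from every start at
polynomially large activities, a correction that makes the sample exact, and
a way to find the weights in time $n^{2+o(1)}$.

\paragraph{Scaling.}
Let $\iota_v$ be $1$ on rows and $-1$ on columns, and put
$\chi_v=\iota_vh_v$. For $x\in\mathbb R^V$, a row $u$ and a column $v$, set
$$\lambda_{uv}(x)=A_{uv}e^{x_v-x_u}.$$
All the quantities above now depend on $x$. We have
$\mu_x(M)\propto e^{x\cdot\chi(M)}$, so $\mu_x$ conditioned on $\Omega$ is
uniform. Also $\per\lambda(x)=e^{-\iota\cdot x}\per(A)$, and $\Phi$ is convex
with gradient $\E\chi$ and Hessian $\Cov(\chi)$. Let $w_{uv}$ be the total
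activity of the matchings whose only holes are $u$ and $v$, divided by
$\per\lambda$.

We identify a weighted graph $H$ with its Laplacian and write
$H(d)=\sum_{uv}H_{uv}(d_u-d_v)^2$. For any symmetric matrix $S$ we likewise
write $S(d)=d^{\sf T}Sd$. Given matchings $X$ and $Y$, let $\Gamma^{X,Y}$ be
the graph that joins the two ends of each path of $X\triangle Y$. Let
$\Gamma=\E\Gamma^{X,Y}$ for independent $X,Y\sim\mu_x$.

The Heilmann--Lieb theorem~\cite{hl} states that
$\sum_M\lambda(M)\prod_v y_v^{h_v(M)}\ne0$ whenever all $y_v$ have positive
real part. In particular $\sum_M\lambda(M)t^{n-|M|}$ has only negative real
roots.

\begin{lem}\label{LEM:static}
At every $x$ the following hold.
\begin{enumerate}
\item[(a)] The degree of $v$ in $\Gamma$ equals $\sum_u|\Cov(h_u,h_v)|$ and
is at most $2p_v$. Hence $\Gamma(d)\le4\sum_vp_vd_v^2$, and $\ln p_v$ is
2-Lipschitz in the maximum norm.
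\item[(b)] $\sum_v\lambda_{uv}p_up_v\le1$ for every node $u$.
\item[(c)] $N/2\le\Phi\le\sum_{u,v}w_{uv}$.
\item[(d)] The remainder $\Phi(x+d)-\Phi(x)-\nabla\Phi(x)\cdot d$ is at least
$\Gamma(d)/(16R)$ if $R\ge\max(1,\|d\|_\infty)$. It is at most $2\Gamma(d)$
if $\|d\|_\infty\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
Given the multigraph $X+Y$, independent fair coins decide how its components
are divided between $X$ and $Y$. A path with ends $u,v$ contributes
$\pm(1_u-1_v)$ to $\chi(X)-\chi(Y)$. Therefore $\Cov(\chi)=\Gamma/2$, and $v$
has degree $2p_v(1-p_v)$. This gives (a). It also shows that holes on
opposite sides are positively correlated, so
$\lambda_{uv}p_up_v\le\lambda_{uv}\E h_uh_v=\mu(uv\in M)$, which gives (b).

For (c), write
$\sum_M\lambda(M)t^{n-|M|}=\per\lambda\cdot\prod_i(1+a_it)$ with $a_i>0$. The
three quantities are $\sum a_i/(1+a_i)$, $\sum\ln(1+a_i)$ and $\sum a_i$.

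For the lower bound in (d), averaging over the coins gives
$$e^{\Phi(x+d)-\Phi(x)}=\E\exp\Big(d\cdot\frac{\chi(X)+\chi(Y)}2
+\sum_{uv\in\Gamma^{X,Y}}\ln\cosh\frac{d_u-d_v}2\Big).$$
Apply Jensen's inequality, and use $\ln\cosh t\ge t^2/(4R)$ for $|t|\le R$.

For the upper bound, extend $Z$ to complex vectors $\zeta$. Adding a constant
to all coordinates does not change it. So by Heilmann--Lieb, $Z(\zeta)\ne0$
if any two imaginary parts differ by less than $\pi$. In particular
$$\varphi(t)=\frac{d}{dt}\ln Z(x+td)=\sum_{j\ge0} \varphi_jt^j$$
is analytic for $|t|\le3/2$. Its coefficients are real, and
$\varphi_1=\Gamma(d)/2$.

Take $t$ in the upper half of this disc, put $\zeta=x+td$, and let
$U=\{v:d_v>\tau\}$. Consider the Laurent polynomial
$y\mapsto Z(\zeta+1_U\ln y)$. For $-\pi<\arg y\le0$ the imaginary parts still
differ by less than $\pi$. Hence its nonzero roots $y_i$ satisfy
$\Im y_i\ge0$ and $y_i\ne1$, and
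$$\Im\sum_{v\in U}\partial_v\ln Z(\zeta)=\sum_i\Im\frac1{1-y_i}\ge0.$$
Integrating over $\tau\in[-1,1]$ gives $\Im\varphi(t)\ge0$. Now
$(3/2)^j\varphi_j=\frac2\pi\int_0^\pi
\Im\varphi(\frac32e^{i\theta})\sin j\theta\,d\theta$ and
$|\sin j\theta|\le j\sin\theta$, so $|\varphi_j|\le j(2/3)^{j-1}\varphi_1$.
The remainder equals $\sum_{j\ge1}\varphi_j/(j+1)\le3\varphi_1$.
\end{proof}

\section{The algorithm.}\label{SEC:algorithm}

The algorithm is acceptance/rejection, with proposals made by annealed
importance sampling~\cite{neal}. Let $J=\lceil5\log_2n\rceil$. A
\emph{schedule} is a sequence $x^0,\dots,x^J$ with
$$\|x^{j+1}-x^j\|_\infty\le1,\qquad \Lambda(x^j)\le2^{-j}n^2\ell^5.$$
It is \emph{good} if also $N(x^j)\le2^{j/2}$ for all $j$. At $x^J$ the
matching is almost always empty, since $Z\le e^{n\Lambda}=1+o(1)$. At the
point $x^0$ of a good schedule it is perfect with probability at least $1/2$,
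since an imperfect matching has at least two holes.
Section~\ref{SEC:schedule} proves the following.

\begin{lem}\label{LEM:schedule}
In expected time $n^{2+o(1)}$ one can compute a schedule that is good with
high probability.
\end{lem}

Divide the segment between $x^{j+1}$ and $x^j$ into
$n_j=\lceil\ell^2\min(2^{j/2},n)\rceil$ equal parts. List the activities at
the division points in order, from $\lambda_1=\lambda(x^J)$ to
$\lambda_r=\lambda(x^0)$. Obtain a last level $\lambda_{r+1}$ by adding
$n^{-5}$ to the activity of every edge in $\lambda_r$, so that
Lemma~\ref{LEM:mix}(b) applies to it. Let $\mu_i$ and $Z_i$ belong to
$\lambda_i$, and let $P_i$ be the kernel that runs its chain for time $t_0$.

A \emph{forward run} starts at $M_0=\emptyset$ and draws $M_i$ from
$P_i(M_{i-1},\cdot)$ for $i=1,\dots,r+1$. It returns $M_{r+1}$ and the weight
$$W=\prod_{i=1}^r\frac{\lambda_{i+1}(M_i)}{\lambda_i(M_i)}.$$
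A \emph{backward run} from $M$ starts at $M_{r+1}=M$ and draws $M_{i-1}$ from
$P_i(M_i,\cdot)$ for $i=r+1,\dots,1$. Its weight is given by the same
formula. For a threshold $W^\circ>0$, define
$$\rho(M)=\E\big[1(M_0=\emptyset)\min(1,W^\circ/W)\big]>0,$$
the expectation being over a backward run from $M$. We cannot compute
$\rho(M)$, but one backward run flips a coin with this probability of heads.
The sampler is given in Figure~\ref{FIG:algorithm}.

\begin{figure}[ht]
\begin{center}
\begin{tabular}{|l|}
\hline
{\bf Exact Perfect Matching}\\[4pt]
{\em Input:} $n\times n$ 0-1 matrix $A$ with $\per(A)>0$\\
{\em Output:} a uniform element $M$ of $\Omega$\\[4pt]
{\bf Repeat}\\
\tab {\bf Compute} a new schedule by Lemma~\ref{LEM:schedule}\\
\tab {\bf Let} $(M^\circ,W^\circ)$ and $(M,W)$ come from two independent
forward runs\\
\tab {\bf Test} the following in order, stopping at the first failure:\\
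\tab\tab 1. pass if $M\in\Omega$\\
\tab\tab 2. pass with probability
$\min(1,W/W^\circ)\,\lambda_r(M)/\lambda_{r+1}(M)$\\
\tab\tab 3. pass with probability $\rho(M^\circ)$\\
\tab\tab 4. pass with probability $\rho(M^\circ)/(2\rho(M))$\\
{\bf Until} all four tests pass\\
\hline
\end{tabular}
\end{center}
\caption{The exact sampler}\label{FIG:algorithm}
\end{figure}

Test 4 needs a Bernoulli factory, a device used for exact sampling in, for
example,~\cite{flegal}. A backward run depends on its start only through the
first step $P_{r+1}$. So for every schedule, good or not,
Lemma~\ref{LEM:mix}(b) gives
\begin{equation}\label{EQN:ratio}
2/3\le\rho(M)/\rho(M^\circ)\le3/2\qquad\text{for all }M,M^\circ.
\end{equation}
Put $a=\rho(M^\circ)$ and $b=\rho(M)$. Repeatedly choose one of these two
coins at random and flip it, until heads appears. The heads comes from the
first coin with probability $s=a/(a+b)\le3/5$, after at most $2/a$ flips on
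average.

Huber's linear factory~\cite{factory} turns a coin of unknown probability
$s\le3/5$ into one of probability $3s/2$, using $O(1)$ flips on average.
Choose $j\ge1$ with probability $\frac12(2/3)^j$, and pass if $j$ flips of
the $3s/2$ coin are all heads. The chance of passing is
$\frac12\sum_{j\ge1}s^j=a/(2b)$, as required. Test 4 thus uses $O(1/a)$
backward runs on average. It is reached only after Test 3, which passes with
probability $a$, so the two tests together use $O(1)$ backward runs on
average.

\subsection{Estimating the permanent.}

Here no correction is needed. Stop a forward run at $M_r$, and record
$$Y=1(M_r\in\Omega)\prod_{i=1}^{r-1}
\frac{\lambda_{i+1}(M_i)}{\lambda_i(M_i)},\qquad Y'=1(M_1=\emptyset).$$
Average each of these over $O(\sigma^{-2})$ runs. The estimate of $\per(A)$
is $e^{\iota\cdot x^0}\overline Y/\overline{Y'}$, or 0 if the denominator
vanishes.

\section{Analyzing the algorithm.}\label{SEC:analysis}

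Fix the schedule, $M^\circ$ and $W^\circ$. For a sequence
$M_0=\emptyset,M_1,\dots,M_{r+1}=M$, multiplying the detailed balance
equations of $P_1,\dots,P_{r+1}$ gives
$$W\prod_iP_i(M_{i-1},M_i)=\lambda_{r+1}(M)\prod_iP_i(M_i,M_{i-1}).$$
Summing over such sequences, a forward run satisfies
\begin{equation}\label{EQN:filter}
\E\big[1(M_{r+1}=M)\min(1,W/W^\circ)\big]
=\lambda_{r+1}(M)\rho(M)/W^\circ.
\end{equation}
Hence a given $M\in\Omega$ is proposed and accepted with probability
\begin{equation}\label{EQN:accept}
\lambda_r(M)\rho(M^\circ)^2/(2W^\circ).
\end{equation}
This is the same for all $M\in\Omega$, so the output is exactly uniform. A
bad schedule affects only the running time. We now prove the two lemmas on
the chain.

\begin{proof}[Proof of Lemma~\ref{LEM:mix}]
Consider the reversible half of the chain in which only rows fire and edges
are deleted at rate 1. Let $-\cL$ be its generator and
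$\cE(f)=\langle f,\cL f\rangle_\mu$ its Dirichlet form. The form of the full
chain is at least $\cE$.

Give each column $v$ a private extra row $*_v$, joined to it with activity 1,
and regard a hole at $v$ as matched to $*_v$. Call rows of both kinds
\emph{sites}. Each column $v$ now jumps to each vacant adjacent site $b$ at
rate $\lambda_{bv}$. A \emph{move} $m$ is a column $v$ with an unordered pair
$a,b$ of sites adjacent to it. Let $G_m=G-v-a-b$, with its own
$\mu_m,\cL_m,\cE_m$. On matchings of $G_m$ define
$\nabla_mf(M)=f(M+av)-f(M+bv)$, and take norms of this function under
$\mu_m$. Then
$$\cE(f)=\sum_m\omega_m\|\nabla_mf\|_2^2,\qquad
\omega_m=\lambda_{av}\lambda_{bv}Z(G_m)/Z.$$

We claim that
\begin{equation}\label{EQN:bochner}
\|\cL f\|_2^2\ge\sum_m\omega_m
\big(\|\nabla_mf\|_2^2+\cE_m(\nabla_mf)\big).
\end{equation}
Expand the left side over ordered pairs of jumps from a common state. There
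are three kinds of pairs.

\emph{Different columns and different targets.} The two jumps span a square
of four states, and the product of $\mu$ with the two rates is the same at
each corner. The products of increments at the four corners sum to
$(f_{00}-f_{01}-f_{10}+f_{11})^2$. These pairs contribute exactly
$\sum_m\omega_m\cE_m(\nabla_mf)$.

\emph{The same column $v$ and different targets.} The jumps span a triangle
of sites $a,b,c$, again with the same weight at each corner. The six products
of increments sum to $(f_a-f_b)^2+(f_b-f_c)^2+(f_c-f_a)^2$. Keeping only the
first square, for triangles with $c=*_v$, gives $\omega_m\|\nabla_mf\|_2^2$
for each move that avoids $*_v$.

\emph{The same target.} These pairs add up to one square for each state and
target. The targets $*_v$ give $\omega_m\|\nabla_mf\|_2^2$ for each move that
uses $*_v$. This proves (\ref{EQN:bochner}).

If $\cL g=f-\E f$, then
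$\Var f=\sum_m\omega_m\langle\nabla_mf,\nabla_mg\rangle$. Cauchy--Schwarz and
(\ref{EQN:bochner}), applied to $g$, give
\begin{equation}\label{EQN:dual}
\Var f\le\sum_m\omega_m\langle\nabla_mf,(1+\cL_m)^{-1}\nabla_mf\rangle.
\end{equation}
In particular the spectral gap is at least 1.

Assume now that all activities are at least $n^{-C}$. Since
$Z/Z(G_m)\le(1+\Lambda)^3$, there is $Q=n^{O(1)}$, with $Q\ge n$, such that
$\sum_m\omega_m\|\nabla_mf\|_1^2\le(Q-1)\|f\|_1^2$ on every induced subgraph.
Put $b_j=j!\,Q^j$. We prove by induction on $j$, for all induced subgraphs at
once, that
\begin{equation}\label{EQN:super}
j\|f\|_2^2\le\cE(f)+b_j\|f\|_1^2.
\end{equation}
The case $j=0$ is trivial. For a function $\psi$ on the matchings of $G_m$,
let $g=(1+\cL_m)^{-1}\psi$. Then $\|g\|_1\le\|\psi\|_1$, so case $j$ gives
$$\langle\psi,g\rangle=2\langle\psi,g\rangle-\|g\|_2^2-\cE_m(g)
\le2\langle\psi,g\rangle-(j+1)\|g\|_2^2+b_j\|\psi\|_1^2
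\le\frac{\|\psi\|_2^2}{j+1}+b_j\|\psi\|_1^2.$$
Insert this in (\ref{EQN:dual}) and add $(\E f)^2\le\|f\|_1^2$. The result is
$\|f\|_2^2\le\cE(f)/(j+1)+Qb_j\|f\|_1^2$, which is case $j+1$.

Let $U(t)$ be the squared $L^2(\mu)$ norm of the density of the full chain at
time $t$. From any start, $U(0)\le n^{O(n)}$. By (\ref{EQN:super}),
$U'\le-jU$ while $U\ge2b_j$. So $U$ falls to $2Q$ within time
$$\sum_{j=1}^{O(n)}\frac{\ln((j+1)Q)}j=O(\ell^2).$$
The spectral gap then gives $U\le1+n^{-C}$ after further time $O(\ell)$.
Doubling the total time and using reversibility with Cauchy--Schwarz proves
(b).

For (a), call an edge small if its activity is below $n^{-C-4}$. Except with
probability $O(n^{-C-1})$, no small edge fires before time $n$, and those
present at the start are gone by time $(C+2)\ell$. From then on the chain
agrees with the chain on the graph without small edges. Part (b), with $C+4$
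in place of $C$, applies to that chain, and its stationary law is within
$n^{-C-2}$ of $\mu$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEM:tail}]
Here $\cE$ is the form of the full chain. Take independent
$X\sim\mu(\cdot\mid h_o=1)$ and $Y\sim\mu$. Follow the path
$u_0=o,v_1,u_1,v_2,\dots$ of $X\triangle Y$, where $u_{i-1}v_i\in Y$ and
$v_iu_i\in X$. Starting from $X^0=X$, obtain $X^i$ by firing $u_{i-1}$ along
$u_{i-1}v_i$. The last $X^i$ has law $\mu$. Indeed, exchanging the path
between $X$ and $Y$ is a weight preserving bijection onto the pairs whose
second matching has a hole at $o$.

Let $G_i=G-\{u_0,v_1,\dots,v_{i-1},u_{i-1}\}$ and
$\theta_i=Z(G_i-v_i)/Z(G_i)$. Given the path up to $v_i$, it stops there with
probability $\theta_i$. Consequently $\Pr(\sum_i\theta_i>s)\le e^{1-s}$.

Fix a path up to $v_i$, and a matching $M$ that contains $u_{j-1}v_j$ for all
$j<i$ and has a hole at $u_{i-1}$. Let $F=\{v_ju_j:j<i\}$. The probability of
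following this path with $X^{i-1}=M$ is
$$\frac{\lambda(M)\,\lambda_{u_{i-1}v_i}\,\lambda(F)\,Z(G_i-v_i)}{Z\cdot Z(G-o)}
=\theta_i\,\mu(M)\,\lambda_{u_{i-1}v_i}\Pr(F\subseteq X).$$
For a fixed transition out of $M$, different paths give disjoint events
$\{F\subseteq X\}$, since on this event the path up to $u_{i-1}$ is the
component of $o$ in $M\cup X$. It follows that
$\E\sum_i(f(X^i)-f(X^{i-1}))^2/\theta_i\le2\cE(f)$ for every $f$. By
Cauchy--Schwarz along the path,
$$\E\big[f(X)^2;\ \textstyle\sum_i\theta_i\le s\big]
\le2\E_\mu f^2+4s\,\cE(f).$$

Put $\tilde h(M)=h_o(M)\Pr(\sum_i\theta_i\le s\mid X=M)$ and
$\psi=\tilde h/(4sp_o)$. We have shown that
$\E_\mu[\psi f^2]-\cE(f)\le\E_\mu f^2$. The Feynman--Kac formula gives
$\E\exp\int_0^1\psi(X_t)\,dt\le e$. So $\int_0^1\tilde h(X_t)\,dt>4s^2p_o$
with probability at most $e^{1-s}$. The remainder
$\int_0^1(h_o-\tilde h)(X_t)\,dt$ has mean at most $e^{1-s}p_o$, and so
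exceeds $p_o$ with probability at most $e^{1-s}$.
\end{proof}

Suppose that $\Lambda\le n^3$, and let $\hat p_v$ be the time average of
$h_v$ over $\lceil\ell^4\rceil$ independent stationary trajectories of unit
length. Truncate each at $O(\ell^2)p_v$, using Lemma~\ref{LEM:tail}, and
apply Chernoff's bound. With high probability,
\begin{equation}\label{EQN:phat}
p_v/2\le\hat p_v\le2p_v\qquad\text{for all }v.
\end{equation}

\subsection{Running Time.}

An \emph{envelope} is a set of numbers $\bar\lambda_e\ge\lambda_e$ whose sum
at each node is $O(\Lambda+1)$, stored in a search tree at each node. We
simulate the chain by proposing firings at the rates $\bar\lambda_e$ and
keeping each with probability $\lambda_e/\bar\lambda_e$. An event costs
$O(\ell)$.

\begin{lem}\label{LEM:cost}
Start the chain for $x$ from $\mu_{x'}$, where $\|x-x'\|_\infty\le1$. Given an
envelope, running it for time $t\ge1$ has expected cost
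$\tO(t(n+N\Lambda))$.
\end{lem}

\begin{proof}
The relative entropy of $\mu_{x'}$ with respect to $\mu_x$ is the remainder
in Lemma~\ref{LEM:static}(d), taken at $x'$. It is therefore $O(N)$, and it
does not increase with time. By Lemma~\ref{LEM:static}(a),
$\ln\E_{\mu_x}\exp\sum_vh_v=\Phi(x+\iota)-\Phi(x)\le e^2N$. The entropy
inequality now bounds the expected number of holes at every time by $O(N)$.
So the expected event rate is $O(n+N\Lambda)$.
\end{proof}

Consider a good schedule. By Lemma~\ref{LEM:mix}(a), with high probability a
forward run can be coupled with independent draws $M_i\sim\mu_i$. Failures of
this coupling add a negligible amount to the expected time, since every run
has expected cost $\tO(n^5)$ from any start. Bad schedules are negligible for
the same reason.

On segment $j$ the envelope $e^2\lambda(x^j)+n^{-5}$ serves throughout, and it
takes time $\tO(n^2)$ to build. By Lemma~\ref{LEM:cost} the segment costs
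$$n_j\cdot\tO(n+2^{j/2}\cdot2^{-j}n^2)=\tO(n^2).$$
For the last level, $Z_{r+1}\le(1+n^{-5})^{n^2}Z_r$, so $\mu_r$ and
$\mu_{r+1}$ are within total variation distance $n^{-3}$. Started from either
law, either chain has $O(1)$ holes on average at all times. Hence a forward
run has expected cost $\tO(n^2)$, and so does a backward run from
$\mu_{r+1}$. By Lemma~\ref{LEM:mix}(b), the laws of $M$ and $M^\circ$ are at
most $2\mu_{r+1}$. Given $M$, $M^\circ$ and $W^\circ$, the expected number of
backward runs is $O(1)$. So the tests also have expected cost $\tO(n^2)$.

It remains to bound the chance of acceptance. For independent draws, the
factor of $W$ belonging to a step from $x$ to $x+d$ has mean $Z(x+d)/Z(x)$.
By Lemma~\ref{LEM:static}(a,d), its second moment divided by its squared mean
is
$$\frac{Z(x+2d)Z(x)}{Z(x+d)^2}\le\exp\big(16N(x+d)\|d\|_\infty^2\big).$$
The product of these ratios over all segments is at most
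\begin{equation}\label{EQN:moment}
\exp\sum_jO\big(\min(2^{j/2},n)/n_j\big)=1+O(1/\ell).
\end{equation}
The final factor of $W$ is at least 1 and has mean $1+o(1)$, and
$Z_1=1+o(1)$. Thus $W$ and $W^\circ$ lie in $[Z_r/2,2Z_r]$ with probability
$1-o(1)$. Fix such a $W^\circ$. Summing (\ref{EQN:filter}) over all $M$ and
using (\ref{EQN:ratio}) gives
$\frac18\le\frac32Z_{r+1}\rho(M^\circ)/W^\circ$, so $\rho(M^\circ)\ge1/25$.
Since $\per\lambda_r\ge Z_r/2$, the sum of (\ref{EQN:accept}) over $\Omega$
is bounded below by a constant. Together with Lemma~\ref{LEM:schedule}, this
proves our main result.

\begin{thm}\label{THM:sample}
For every bipartite graph with $n$ nodes on each side and at least one
perfect matching, the algorithm of Figure~\ref{FIG:algorithm} returns an
exactly uniform perfect matching in expected time $n^{2+o(1)}$.
\end{thm}

\subsection{Estimating the Permanent.}

Run each chain for time $O(t_0\log(2/\sigma))$ in place of $t_0$. With high
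probability all $O(\sigma^{-2})$ runs can then be coupled with independent
draws $M_i\sim\mu_i$. For these, $\E Y=\per\lambda_r/Z_1$ and $\E Y'=1/Z_1$.
On a good schedule both variables have bounded relative variance, by
(\ref{EQN:moment}) and $\mu_r(\Omega)\ge1/2$. By Chebyshev's inequality the
estimate is within a factor $1+\sigma$ with probability at least $3/4$. Take
the median of $O(\log(2/\delta))$ estimates, each with its own schedule.

\begin{thm}\label{THM:count}
For every $n\times n$ 0-1 matrix and all $\sigma,\delta\in(0,1)$, the
permanent can be estimated to within a factor $1+\sigma$, with probability at
least $1-\delta$, in expected time
$$\big(n^{2+o(1)}+\tO(n^2/\sigma^2)\big)\log(2/\delta).$$
\end{thm}

\section{Scaling an Arbitrary Graph.}\label{SEC:schedule}

We now prove Lemma~\ref{LEM:schedule}. When there are about $k$ holes, we
will keep $\Lambda$ of order $n^2/k^2$, so that a unit of simulated time
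costs about $n^2/k$. We can therefore afford about $k$ steps to reduce $\Phi$
by a constant factor. We first show that a good scaling lies within distance
about $k$. To reach it we must control the sampling noise, and we must avoid
reading the whole matrix at every step.

The method combines momentum~\cite{nesterov} with the accumulated quadratic
form of the online Newton step~\cite{hak}. The use of expanders to follow the
slacks of a dense graph comes from~\cite{blnpssw}, and measuring steps against
a logarithmic barrier in an $L^1$ norm is in the spirit of~\cite{flow,dual}.
We use three published algorithms, each correct with high probability.
\begin{enumerate}
\item[(A)] Minimum cost flow with $m$ arcs and polynomially bounded integer
data can be solved, with optimal dual potentials, in time
$m^{1+o(1)}$~\cite{flow}.
\item[(B)] Given a weighted graph $H$ with $m$ edges, one can find in time
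$\tO(m+n)$ a graph $H'$ with $\tO(n)$ edges and
$(1-\ell^{-2})H\preceq H'\preceq H$~\cite{klp}.
\item[(C)] For some $\phi=\ell^{-O(1)}$, the edges of a graph can be kept
explicitly partitioned into $\phi$-expanders with $\tO(n)$ nodes in total.
The amortized time is $\tO(1)$ per insertion or deletion, even when these are
chosen adaptively~\cite{dynamic}. Here a $\phi$-expander is a graph in which
every cut has at least $\phi$ times as many edges as the smaller of the
degree sums of its two sides.
\end{enumerate}

\subsection{A Nearby Target.}

\begin{lem}\label{LEM:target}
If $\Lambda(x)\le n^3$, there is $x^*$ with
$\|x^*-x\|_\infty\le\Phi(x)+8\ell$, with $\Phi(x^*)\le1/n$, and with all
activities at most $n^8$.
\end{lem}

\begin{proof}
For rows $u,u'$ and columns $v,v'$ we have
$w_{uv}\lambda_{u'v}w_{u'v'}\le w_{uv'}$, a variant of an inequality
in~\cite{jsv}. To see this, superimpose a matching with holes $u,v$, a
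matching with holes $u',v'$, and the edge $u'v$. The result consists of a
path from $u$ to $v'$, some doubled edges, and $j$ longer cycles. It arises
in at most $2^j$ ways. It splits in exactly $2^j$ ways into a perfect
matching and a matching with holes $u,v'$.

Let $a_u=1+\sum_vw_{uv}\le e^{\Phi(x)}$ and $b_v=1+\sum_u\lambda_{uv}a_u$.
The inequality gives $w_{uv}b_v\le2n^4a_u$. Put $x^*_u=x_u-\ln(n^8a_u)$ on
rows and $x^*_v=x_v-\ln b_v$ on columns. The new activities are
$n^8\lambda_{uv}a_u/b_v\le n^8$, and the new values of $w_{uv}$ are
$w_{uv}b_v/(n^8a_u)\le2n^{-4}$. Now apply Lemma~\ref{LEM:static}(c).
\end{proof}

\subsection{Following the Edges.}\label{SEC:edges}

Let $K=\ell^2/\phi$, and call $s_e(x)=K-\ln\lambda_e(x)$ the \emph{slack} of
$e$. If $e$ joins row $u$ to column $v$, a step $d$ changes its slack by
$\nabla_ed=d_u-d_v$. At the points we visit, $K/2\le s_e\le n^{O(1)}$.

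We store an old value $\bar s_e$ of each slack; to \emph{refresh} $e$ is to
set $\bar s_e=s_e$. Place $e$ in class $j$ if $2^j\le\bar s_e<2^{j+1}$, and
partition each class by (C). Summing over all the expanders $X$, with $j(X)$
the class of $X$, define
$$\|d\|_*=\sum_X2^{-j(X)}\min_{b_X\in\mathbb R}\sum_v\deg_X(v)|d_v-b_X|.$$
This expression has $\tO(n)$ terms. The triangle inequality, and expansion
applied to the level sets of $d$ on either side of a weighted median, give
\begin{equation}\label{EQN:star}
\frac\phi2\|d\|_*\le\sum_e\frac{|\nabla_ed|}{\bar s_e}\le\|d\|_*.
\end{equation}

After a step $d$, take the minimizing values $b_X$. For every $X$ and
$v\in X$, refresh each edge of $X$ at $v$ independently with probability
$\min(1,K^22^{-j(X)}|d_v-b_X|)$. By skipping geometrically through the edge
lists, this takes expected time $\tO(n+\|d\|_*)$, amortized over the updates
to (C). An edge escapes with probability at most
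$\exp(-K^2|\nabla_ed|/\bar s_e)$. So after any refresh, the chance that its
slack travels a distance $\bar s_e/K$ without another one is at most
$e^{-K}$. With high probability, throughout polynomially many steps,
\begin{equation}\label{EQN:stale}
|s_e-\bar s_e|\le\bar s_e/K.
\end{equation}
Then $\bar\lambda_e=\exp(K-(1-1/K)\bar s_e)$ is an envelope. It is at least
$\lambda_e$; it is at most $e^4\lambda_e$ if $\bar s_e\le2K$, and at most
$1/n$ otherwise. At each refresh we update the envelope and the sums
$\sum_{e\ni v}1/\bar s_e$.

\subsection{Accumulated Noise.}

Our sampling errors will be flows in graphs of small degree. The next lemma
bounds their total effect by the sum of the degree bounds, with no factor for
the number of steps. The entropy argument is modelled on the analysis of the
cut-matching game in~\cite{kkov}.

\begin{lem}\label{LEM:noise}
Let $D$ be a positive diagonal matrix and $T\le n^2$. For $0\le t<T$, let
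$G_t$ be a weighted graph on $V$ in which each $v$ has degree at most $D_v$.
Let $\xi_t$ be a vector with
$|\xi_t\cdot\psi|\le\sum_{uv}(G_t)_{uv}|\psi_u-\psi_v|$ for all $\psi$. Then
$$\sum_{t<T}\xi_t^{\sf T}\Big(n^{-2}D+\sum_{i\le t}G_i\Big)^{-1}\xi_t
=O(\ell^3)\tr D.$$
\end{lem}

\begin{proof}
At time $s\in[t,t+1)$ write $H=G_t$ and $S=n^{-2}D+\sum_{i\le t}G_i$. Put
$\alpha_j=2^j/T$ for $0\le j\le q$, where $q=O(\ell)$ is least with
$\alpha_q\ge n^2$. Let $Q_0(s)=I$. For $j\ge1$ let $Q_j(s)$ solve
$Q_j'=-\alpha_jD^{-1}HQ_j$ with $Q_j(0)=I$. Each $Q_j$ is a stochastic matrix
that preserves the measure $D$. For probability vectors write
$\mathrm{h}(P,P')^2=\sum_a(\sqrt{P_a}-\sqrt{P'_a})^2$, and set
$$I_j(s)=\sum_{uv}H_{uv}\,\mathrm{h}\big(Q_j(u,\cdot),Q_j(v,\cdot)\big)^2.$$

The entropy $-\sum_{v,a}D_vQ_j(v,a)\ln Q_j(v,a)$ lies between $0$ and
$\ln(2n)\tr D$. For $j\ge1$ its derivative is at least $4\alpha_jI_j$, because
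$(a-b)(\ln a-\ln b)\ge4(\sqrt a-\sqrt b)^2$. Also $I_0\le\tr D$. So for every
$j$,
\begin{equation}\label{EQN:entropy}
\int_0^T\alpha_jI_j(s)\,ds=O(\ell)\tr D.
\end{equation}

Fix $\psi$ and $j\ge1$. Let $\psi_s=Q_j(s)\psi$ and
$\Delta=\psi^{\sf T}D(\psi-\psi_s)$. With integrals taken from time $0$ to
time $s$,
$$\Delta=\alpha_j\int\psi^{\sf T}H\psi_{s'}
\le\frac{\alpha_j}2\int H(\psi)+\frac{\alpha_j}2\int H(\psi_{s'}),\qquad
\alpha_j\int H(\psi_{s'})=\frac{D(\psi)-D(\psi_s)}2\le\Delta.$$
Hence $\Delta\le\alpha_jS(\psi)$. Since $Q_j$ preserves $D$, this says
\begin{equation}\label{EQN:travel}
\sum_{v,a}D_vQ_j(v,a)(\psi_a-\psi_v)^2=2\Delta\le2\alpha_jS(\psi).
\end{equation}
The bound is trivial for $j=0$.

Now write $\psi=Q_q\psi+\sum_{j<q}\psi^j$, where
$\psi^j=Q_j\psi-Q_{j+1}\psi$. The value $\psi^j_v$ is the mean of
$\psi_a-\psi_b$ under the product of $Q_j(v,\cdot)$ and $Q_{j+1}(v,\cdot)$.
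We use the facts that $\mathrm{h}^2$ is subadditive on products, and that
$|\E_Pf-\E_{P'}f|\le\mathrm{h}(P,P')(2\E_Pf^2+2\E_{P'}f^2)^{1/2}$.
Cauchy--Schwarz over the edges, the degree bound and (\ref{EQN:travel}) then
give
$$\sum_{uv}H_{uv}|\psi^j_u-\psi^j_v|
=O\Big(\sqrt{(I_j+I_{j+1})\,\alpha_jS(\psi)}\Big).$$
In the same way $Q_q\psi$ contributes at most
$\sqrt{2I_qD(\psi)}\le\sqrt{2\alpha_qI_qS(\psi)}$. Adding these bounds,
$(\xi_t\cdot\psi)^2\le O(\ell)S(\psi)\sum_j\alpha_jI_j(s)$ for all $\psi$.
So $\xi_t^{\sf T}S^{-1}\xi_t\le O(\ell)\sum_j\alpha_jI_j(s)$. Integrate over
$s$ and use (\ref{EQN:entropy}).
\end{proof}

\subsection{One Round.}

A round has a parameter $\eps$ with $1/(2n\ell^2)\le\eps\le1/100$. Put
$$k=\eps n,\qquad \beta=\eps/n,\qquad \eta=1/1000,\qquad R=(k+1)\ell^3,\qquad
T=20\lceil R\ell^2\rceil.$$
Its objective is $F(x)=\Phi(x)+\eps\ln\per\lambda(x)$, which has gradient
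$g_v=\iota_v(p_v-\eps)$. Since $e^{-\Phi}\le\per\lambda\le\Lambda^n$,
\begin{equation}\label{EQN:sandwich}
(1-\eps)\Phi\le F\le\Phi+O(k\ell)\qquad\text{when }\Lambda\le n^9.
\end{equation}
The round starts at a point $x_0$, with $z_0=x_0$. Let $\mathcal B$ be the
box $\|z-x_0\|_\infty\le R$. Build the structure of Section~\ref{SEC:edges}
at $x_0$. Choose $\tau$ uniformly from $\{0,\dots,T/20-1\}$, perform the
following steps for $t=0,\dots,\tau-1$, and return $x_\tau$.

\begin{enumerate}
\item Compute estimates $\hat p$ at $x_t$ as in (\ref{EQN:phat}). Call $v$
\emph{low} if $\hat p_v<\eps/4$, and \emph{high} if $\hat p_v>4\eps$. Let the
correction $c_t$ be $2\eta\iota_v$ at low nodes, $-\eta\iota_v$ at high nodes
and $0$ elsewhere. Let $D_t$ be the diagonal matrix whose entry at $v$ is
$\ell^3$ times the largest of $\eps$ and all values of $\hat p_v$ so far in
the round.

\item Run $\lceil\ell^7\rceil$ new independent stationary trajectories of
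unit length at $x_t$. Let $\hat g$ be the time average of $\chi-\eps\iota$
over them. With $X,Y$ the first two, let
$\hat\Gamma_t=\int_0^1\Gamma^{X_s,Y_s}\,ds$.

\item Let $S_t=D_t+H_t$, where $H_t$ is a sparse version of
$\sum_{i<t}\hat\Gamma_i$, described below. Put $d^\circ=(z_t-x_t)/T$ and
$$f(d)=\beta\Big(\frac\phi2\|d\|_*-\sum_e\frac{\nabla_ed}{\bar s_e}\Big).$$
Subject to $x_t+Td\in\mathcal B$, let $d_t$ minimize
\begin{equation}\label{EQN:step}
\hat g\cdot d+16\hat\Gamma_t(d)+f(d)+S_t(d-d^\circ).
\end{equation}

\item Set $z_{t+1}=x_t+Td_t$ and $x_{t+1}=x_t+d_t+c_t$. Refresh edges as in
Section~\ref{SEC:edges}.
\end{enumerate}

The term $f$ discourages steps that would refresh many edges. In step $t$,
both $f$ and $\|\cdot\|_*$ refer to the stored slacks and expanders at the
start of that step.

\paragraph{Implementation.}
We use a single copy of the chain. It runs for time $t_0$ before each
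recorded trajectory, and again before $x_t$ changes. By
Lemma~\ref{LEM:mix}(a), with high probability the recorded trajectories can
be coupled with independent stationary ones, and the state carried to
$x_{t+1}$ with an independent draw from $\mu_{x_t}$. Thus
Lemma~\ref{LEM:cost} applies. To compute $\hat\Gamma_t$, store the paths and
cycles of $X_s+Y_s$ in balanced trees. Each jump changes $O(1)$ of them and
costs $O(\ell)$.

We form $H_t$ by merging equal blocks of the graphs $\hat\Gamma_i$ as in a
binary counter, applying (B) to each new block. Every $\hat\Gamma_i$ passes
through (B) $O(\ell)$ times. So $H_t$ has $\tO(n)$ edges, and
\begin{equation}\label{EQN:sparse}
H_{t+1}\preceq H_t+\hat\Gamma_t,\qquad
H_t\succeq\tfrac12\sum_{i<t}\hat\Gamma_i.
\end{equation}

With the $b_X$ as extra variables, (\ref{EQN:step}) is a sum of convex
functions of single variables and of differences of two variables. It can be
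minimized to accuracy $n^{-C}$ with $O(\ell)$ calls to (A), as follows.
Translate each term $\psi$ so that its current argument is $0$ and
$\psi(0)=0$. Replace it by its piecewise linear interpolant $\bar\psi$ at $0$
and at $O(\ell)$ points $\pm2^in^{-C'}$, where $C'$ is a large constant.
Convexity gives $\bar\psi\ge\psi$, and also $\bar\psi(y/2)\le\psi(y)/2$ for
$|y|\ge n^{-C'}$. So minimizing the interpolated sum halves the gap to the
optimal value, up to a negligible error. That minimization is the linear
programming dual of a minimum cost flow problem with $O(\ell)$ arcs per term,
whose data can be rounded to multiples of $n^{-2C'}$. Since
$S_t\succeq I/n$, the minimizer $d_t$ is found to any inverse polynomial
accuracy.

Every quantity in the analysis below is bounded by a fixed power of $n$. We
stop the analysis at the first failure of a high probability event. Such
failures, and the numerical errors, change the expectations below by
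$O(n^{-10})$, and we omit this term.

\begin{lem}\label{LEM:round}
There is a constant $C_0\ge1$ with the following property. Suppose that
$\Lambda(x_0)\le C_0/\eps^2$ and $\Phi(x_0)\le k\ell^3$, and that a draw from
$\mu_{x_0}$ is available. Then the round keeps $\Lambda\le C_0/\eps^2$, takes
expected time $n^{2+o(1)}$, and satisfies
$$\E\Phi(x_\tau)\le0.99\,\Phi(x_0)+O(k\ell).$$
\end{lem}

\begin{proof}
\emph{The steps are short.} Since
$x_{t+1}=(1-1/T)x_t+z_{t+1}/T+c_t$, induction gives
$\|x_t-x_0\|_\infty\le R+2\eta t$. So for $t\le T/20$, every point of
$\mathcal B$ is within $2R+\eta T/10\le\eta T/4$ of $x_t$. In particular
$\|d_t\|_\infty\le\eta/4$.

An edge with a low end has its activity multiplied by at most
$e^{-2\eta+\eta+\eta/2}$. Both ends of any other edge have $p_v\ge\eps/8$. By
Lemma~\ref{LEM:static}(b), the activities of such edges sum to at most
$64/\eps^2$ at each node, and a step at most doubles them. Therefore
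$\Lambda(x_{t+1})\le e^{-\eta/2}\Lambda(x_t)+128/\eps^2$. This proves the
claim on $\Lambda$.

\emph{The effect of one step.} Let $p,g,\Gamma$ be taken at $x_t$, and let
$\kappa_t$ be the sum of $p_v+\eps$ over the low and high nodes. Low nodes
have $p_v\le\eps/2$ and high nodes have $p_v\ge2\eps$. So
$g\cdot c_t\le-\eta\kappa_t/3$, while $\Gamma(c_t)\le16\eta^2\kappa_t$. By
Lemma~\ref{LEM:static}(d),
$$F(x_{t+1})-F(x_t)\le g\cdot d_t+4\Gamma(d_t)-\eta\kappa_t/4.$$

Define the barrier $B(x)=-\beta\sum_e\ln s_e(x)$. It varies by $O(k\ell)$
over the whole round. Using $-\ln(1+y)\le-y+y^2$ for $|y|\le1/2$, together
with (\ref{EQN:star}) and (\ref{EQN:stale}),
$$B(x_t+d_t)-B(x_t)\le-\beta\sum_e\frac{\nabla_ed_t}{\bar s_e}
+\frac{6\beta}K\|d_t\|_*\le f(d_t)-\frac{\beta\phi}4\|d_t\|_*.$$
The correction moves at most $\kappa_t/\eps$ nodes. So it changes $B$ by
$O(\kappa_t/K)$, and likewise $\beta\|c_t\|_*=O(\kappa_t/K)$. Altogether,
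\begin{equation}\label{EQN:descent}
(F+B)(x_{t+1})-(F+B)(x_t)+\frac\eta5\kappa_t+\frac{\beta\phi}4\|d_t\|_*
\le g\cdot d_t+4\Gamma(d_t)+f(d_t).
\end{equation}

\emph{Comparison with the target.} Let $x^*\in\mathcal B$ be the point that
Lemma~\ref{LEM:target} gives for $x_0$, and put $d^*=(x^*-x_t)/T$. By
(\ref{EQN:sandwich}), $F(x^*)=O(k\ell)$. The lower bound in
Lemma~\ref{LEM:static}(d), with radius $\eta T/4$, gives
$F(x^*)\ge F(x_t)+Tg\cdot d^*+250\,T\,\Gamma(d^*)$. All slacks at $x^*$ are
positive, so $\nabla_ed^*\ge-s_e(x_t)/T$. Then (\ref{EQN:star}) gives
$f(d^*)\le\beta\sum_e(|\nabla_ed^*|-\nabla_ed^*)/\bar s_e\le4k/T$. Hence
\begin{equation}\label{EQN:compare}
g\cdot d^*+16\Gamma(d^*)+f(d^*)\le\frac{O(k\ell)-F(x_t)}T.
\end{equation}

The vector $d^*$ is feasible in (\ref{EQN:step}). By strong convexity, its
value exceeds the minimum by at least $(S_t+\hat\Gamma_t)(d_t-d^*)$. That is,
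\begin{equation}\label{EQN:optimal}
\hat g\cdot d_t+16\hat\Gamma_t(d_t)+f(d_t)+S_t(d_t-d^\circ)
\le\hat g\cdot d^*+16\hat\Gamma_t(d^*)+f(d^*)+\Theta_t,
\end{equation}
where
$$\Theta_t=T^{-2}\big[S_t(z_t-x^*)-(S_t+\hat\Gamma_t)(z_{t+1}-x^*)\big].$$

Let $\E_t$ denote expectation given everything up to and including item 1 of
step $t$. This fixes $S_t$, $f$, $d^\circ$ and $d^*$. With $\xi_t=\hat g-g$,
we have $\E_t\xi_t=0$ and $\E_t\hat\Gamma_t=\Gamma$. Next,
$$\xi_t\cdot d_t\ge\xi_t\cdot d^\circ-\tfrac12S_t(d_t-d^\circ)
-\tfrac12\xi_t^{\sf T}S_t^{-1}\xi_t.$$
By Lemmas~\ref{LEM:tail} and~\ref{LEM:static}(a), the degrees of $v$ in
$\hat\Gamma_t$ and in $\Gamma$ are $O(\ell^2)p_v\le(D_t)_v/100$. So
$16\hat\Gamma_t+8\Gamma\preceq S_t/2$. Passing from $d_t$ to $d^\circ$, where
$\E_t\hat\Gamma_t(d^\circ)=\Gamma(d^\circ)$, and back again gives
$$4\E_t\Gamma(d_t)\le16\E_t\hat\Gamma_t(d_t)
+\E_t(16\hat\Gamma_t+8\Gamma)(d_t-d^\circ)
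\le16\E_t\hat\Gamma_t(d_t)+\tfrac12\E_tS_t(d_t-d^\circ).$$
Combine the last two displays with (\ref{EQN:compare}) and
(\ref{EQN:optimal}). The right side of (\ref{EQN:descent}) has conditional
expectation at most
\begin{equation}\label{EQN:errors}
\frac{O(k\ell)-F(x_t)}T+\E_t\Theta_t
+\tfrac12\E_t\,\xi_t^{\sf T}S_t^{-1}\xi_t.
\end{equation}

\emph{The two error terms.} Consider the first $b$ steps, where
$1\le b\le T/20$, and let $D=D_{b-1}$. From the definition of $D$,
$$\tr D\le\ell^3\Big(8k+2\sum_{t<b}\kappa_t\Big).$$
By (\ref{EQN:sparse}),
$S_{t+1}\preceq S_t+\hat\Gamma_t+(D_{t+1}-D_t)$. Since
$\|z_t-x^*\|_\infty\le2R$, the terms $\Theta_t$ telescope to
$$\sum_{t<b}\Theta_t\le(2R/T)^2\tr D\le\ell^{-4}\tr D.$$

For the noise, let $\xi'_t=\int_0^1(\chi(X_s)-\chi(Y_s))\,ds$, with $X,Y$ the
two trajectories that define $\hat\Gamma_t$. By independence,
$$\E_t\,\xi_t^{\sf T}S_t^{-1}\xi_t
\le\ell^{-7}\,\E_t\,{\xi'_t}^{\sf T}S_t^{-1}\xi'_t.$$
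Each path of $X_s\triangle Y_s$ contributes $\pm(1_u-1_v)$ to the integrand.
So $\xi'_t$, $\hat\Gamma_t$ and $D$ satisfy the hypotheses of
Lemma~\ref{LEM:noise}. Also $n^{-2}D\preceq D_t$ and
$\hat\Gamma_t\preceq D_t$, which with (\ref{EQN:sparse}) gives
$n^{-2}D+\sum_{i\le t}\hat\Gamma_i\preceq2S_t$. The noise terms therefore
have expected sum $O(\ell^{-4})\E\tr D$.

Both errors are thus $O(1/\ell)(k+\E\sum_{t<b}\kappa_t)$, and the terms
$\eta\kappa_t/5$ in (\ref{EQN:descent}) absorb the second part. Summing
(\ref{EQN:descent}) and (\ref{EQN:errors}), we obtain for every $b\le T/20$
\begin{equation}\label{EQN:total}
\E F(x_b)+\frac1T\sum_{t<b}\E F(x_t)
+\E\sum_{t<b}\Big(\frac\eta6\kappa_t+\frac{\beta\phi}4\|d_t\|_*\Big)
\le F_0,
\end{equation}
where $F_0=F(x_0)+O(k\ell)$.

\emph{Progress.} Let $U_b=T^{-1}\sum_{t<b}\E F(x_t)$. By (\ref{EQN:total}),
$U_{b+1}\le U_b+(F_0-U_b)/T$. So
$$\E F(x_\tau)=20\,U_{T/20}\le20\big(1-(1-1/T)^{T/20}\big)F_0\le0.98\,F_0.$$
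The bound on $\E\Phi(x_\tau)$ now follows from (\ref{EQN:sandwich}).

\emph{Time.} We have $F_0=\tO(k)$. So (\ref{EQN:total}) gives
$\E\sum_t\kappa_t=\tO(k)$ and
$\E\sum_t\|d_t+c_t\|_*=\tO(k/\beta)=\tO(n^2)$. Refreshing edges therefore
costs $\tO(Tn+n^2)=\tO(n^2)$. Since $N(x_t)\le16k+\kappa_t$,
Lemma~\ref{LEM:cost} bounds the expected cost of simulation by
$$\tO\big(Tn+(Tk+k)\,n^2/k^2\big)=\tO(n^2).$$
The same bound holds for the total size of the inputs to (A) and (B).
\end{proof}

\subsection{Building the Schedule.}

\begin{proof}[Proof of Lemma~\ref{LEM:schedule}]
Start from $\lambda=A/n$. Here $\Lambda\le1$ and $\Phi=O(n\ell)$, and a draw
from $\mu$ costs $\tO(n)$. Perform rounds beginning with $\eps=1/100$,
multiplying $\eps$ by $0.995$ each time, and stop after the first round with
$k\le\ell^{-2}$. There are $O(\ell)$ rounds.

Count a run as failed once a round begins with $\Phi>k\ell^3$. By
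Lemma~\ref{LEM:round} and induction, the expectation of $\Phi$ over the runs
that have not yet failed is $O(k\ell)$ at the start and end of every round.
By Markov's inequality, each round fails with probability $O(\ell^{-2})$. So
with probability $1-o(1)$ we reach, in time $n^{2+o(1)}$, a point $x^0$ with
$N\le2\Phi\le1/10$ and $\Lambda=O(\eps^{-2})=O(n^2\ell^4)$.

Let $\eps$ now have its final value, and put $\eps_j=2^{j/2}\eps$. Given
$x^j$, compute all its activities directly, check that
$\Lambda(x^j)\le2^{-j}n^2\ell^5$, and compute estimates $\hat p$ as in
(\ref{EQN:phat}). Obtain $x^{j+1}$ by adding $\iota_v$ at each node with
$\hat p_v\le2\eps_j$. An edge with a moved end loses a factor of at least $e$
in activity. Both ends of any other edge have $p_v>\eps_j$. So
Lemma~\ref{LEM:static}(b) gives
$$\Lambda(x^{j+1})\le\Lambda(x^j)/e+\eps_j^{-2},$$
and hence $\Lambda(x^j)=O(\eps_j^{-2})=O(2^{-j}n^2\ell^4)$. By
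Lemma~\ref{LEM:static}(a), the moved nodes have $p_v=O(\eps_j)$ along the
whole step, and $|\partial N/\partial x_v|\le2p_v$. So the step raises $N$ by
$O(n\eps_j)$, which gives $N(x^j)\le2^{j/2}/4$. By Lemma~\ref{LEM:cost}, this
stage costs $\tO(n^2)$.

Abandon the attempt if a check on $\Lambda$ fails, if
$\sum_v\hat p_v>2^{j/2}/2$ at some $x^j$, or if the total time exceeds a
cutoff $n^{2+o(1)}$. With a suitable cutoff, an attempt succeeds with
probability at least $1/2$, and we repeat until one does. The checks on
$\Lambda$ make the output a schedule with certainty. Lemma~\ref{LEM:mix}(a)
holds from every start, so (\ref{EQN:phat}) holds in the last stage with high
probability whatever happened before it. The output is therefore good with
high probability.
\end{proof}

The scaling procedure uses only that the nonzero entries of $A$ lie in
$[\exp(-n^{O(1)}),1]$ and that $\per(A)\ge e^{-n}$. Consider a nonnegative
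matrix of positive permanent whose nonzero entries have polynomially bounded
logarithms. Scaling it by optimal dual potentials for the assignment problem
with weights $\lceil\ln A_{uv}\rceil$ puts it in this form. Both theorems
therefore hold for such matrices, and by (\ref{EQN:accept}) a matching is
drawn with probability proportional to the product of its entries.

The hidden constants and powers of $\ln n$ are large, and we make no claim
that the method is practical. The only overhead beyond a power of $\ln n$
comes from (A), so a nearly linear minimum cost flow algorithm would give
time $\tO(n^2)$. For sparse graphs given by edge lists the quadratic lower
bound does not apply, and we do not know whether time $|E|^{1+o(1)}$ is
possible.

\end{document}
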